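\documentclass{amsart}

\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\I}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\bB}{\mathbb{B}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\BW}{\mathrm{BW}}
\newcommand{\rest}{{\restriction}}
\newcommand{\bv}[1]{[\![#1]\!]}
\DeclareMathOperator{\dom}{dom}
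\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Convergent sequences in compact spaces and Efimov's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Efimov asked in 1969 whether every infinite compact Hausdorff space contains a nontrivial convergent sequence or a copy of $\beta\omega$. Counterexamples are known under many additional axioms.

We prove that a positive answer is consistent relative to large cardinals: if $\aleph_\omega$ is a strong limit cardinal and $2^{\aleph_\omega}=\aleph_{\omega+2}$, then it holds in a ccc forcing extension. In this model an ideal $\mathcal{I}$ on $\omega$ is nowhere maximal if and only if every infinite compact $\mathrm{BW}(\mathcal{I})$ space contains a nontrivial convergent sequence.

In the same model every compact sequential space has sequential order at most $2$. Thus, relative to large cardinals, both Efimov's problem and the Arhangel'ski\u{\i}--Franklin problem are independent of ZFC.
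\end{abstract}

\maketitle

\section{Introduction}

Our terminology is explained in Section \ref{sec:prelim}. All spaces are Hausdorff.

\begin{definition}
Given an ideal $\I$ on $\omega$, the class $\BW(\I)$ consists of the spaces in which each sequence has an $\I$-convergent subsequence indexed by a set not belonging to $\I$.
\end{definition}

At one end of this scale is $\BW(\Fin)$, the class of sequentially compact spaces. At the other end are the classes given by maximal ideals, which contain all compact spaces \cite{Bernstein}. Kwela and Lesner \cite{KL} characterized, under CH, the inclusions between the classes given by $\mathbf{F_\sigma}$ ideals. The spaces with which they separate these classes are not compact. They ask what happens for compact spaces, and to what extent the answers depend on additional axioms. We study the basic question behind the compact case: how much ordinary convergence has to be present in a compact space?

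The space $\beta\omega$ has no nontrivial convergent sequences, and it is in $\BW(\I)$ only if some restriction of $\I$ is maximal. Efimov \cite{Efimov} asked whether it is the only obstruction.

\begin{definition}
An \emph{Efimov space} is an infinite compact space which contains neither a nontrivial convergent sequence nor a copy of $\beta\omega$.
\end{definition}

Fedorchuk constructed Efimov spaces under CH \cite{Fed75} and under $\mathfrak{s}=\aleph_1$ together with $2^{\aleph_0}=2^{\aleph_1}$ \cite{Fed77}. Dow \cite{DowSplit} obtained one from $\cf([\mathfrak{s}]^{\aleph_0})=\mathfrak{s}$ and $2^{\mathfrak{s}}<2^{\cc}$. Dow and Shelah \cite{DowShelah} obtained one from $\mathfrak{b}=\cc$, so in particular from Martin's axiom. For further examples see \cite{BrianDow,DowChar,DowFremlin} and the survey \cite{Hart}. To our knowledge, no model without Efimov spaces was known.

A second question concerns iterated limits. The ideals $\Fin$ and $\Fin^2$ determine the same class of spaces \cite[Example 4.4]{KL}, but not the same limit points, as a $\Fin^2$-limit may be reachable only by taking ordinary limits twice. The problem of Arhangel'ski\u{\i} and Franklin \cite{AF} asks how many such steps can be needed in a compact sequential space. There are examples of sequential order $\omega_1$ under CH \cite{Bashkirov} and of order $4$ under $\mathfrak{b}=\cc$ \cite{DowOrder}. In ZFC no example of order greater than $2$ has been found.

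We start with a model of
\begin{equation}\tag{H}
\aleph_\omega\text{ is a strong limit cardinal and }2^{\aleph_\omega}=\aleph_{\omega+2}
\end{equation}
and show that it has a ccc extension in which:
\begin{itemize}
\item there are no Efimov spaces (Theorem \ref{thm:efimov});
\item every regular sequentially compact space of countable tightness is sequential of order at most $2$ (Corollary \ref{cor:order}).
\end{itemize}
The first statement yields a characterization of nowhere maximal ideals by their compact $\BW(\I)$ spaces (Corollary \ref{cor:BW}). The consistency of (H) requires large cardinals, and we do not know whether they can be avoided in our results.

The forcing, described in Section \ref{sec:forcing}, just adds pseudointersections to all centered families of size $\aleph_\omega$. Two of its properties are variants of known ones. Proposition \ref{prop:models}(a) is a form of the $\aleph_{\omega+1}$-Freese--Nation property of \cite{FKS,FS}. Proposition \ref{prop:centered} elaborates the folklore fact that a $\sigma$-centered forcing can separate two families only if they are countably separated. Chain conditions were used to obtain convergent $\omega_1$-sequences in \cite{DowHart}, and long convergent sequences in extremally disconnected spaces appear in \cite{BSV}. The new step, carried out in Section \ref{sec:diagonal}, turns long sequences into an ordinary one. We arrange sequences of lengths $\theta_n<\aleph_\omega$ to converge to a common point, and use pcf theory to pick one term from each of them. The topological results are proved in Section \ref{sec:main}, and Section \ref{sec:last} lists some questions.

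\section{Preliminaries}
\label{sec:prelim}

\subsection{Ideals and families of sets}

Ideals on $\omega$ are proper and contain $\Fin$, the ideal of finite sets. An ideal $\I$ is \emph{nowhere maximal} if every $A\notin\I$ splits into two sets not in $\I$. All Borel ideals are nowhere maximal. A sequence $(x_n)_{n\in A}$ is \emph{$\I$-convergent} to $x$ if each neighborhood of $x$ contains all $x_n$ except for a set of indices belonging to $\I$. The ideal $\Fin^2$ consists of the subsets of $\omega^2$ with only finitely many infinite vertical sections.

We write $A\subseteq^* B$, and say that $B$ \emph{almost contains} $A$, if $A\setminus B$ is finite. A family $\cF\subseteq\cP(\omega)$ is \emph{centered} if all its finite subfamilies have infinite intersections. A \emph{pseudointersection} of $\cF$ is an infinite set almost contained in each member of $\cF$.

\subsection{Topological notions}

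A convergent sequence is \emph{nontrivial} if it is injective. For $A\subseteq X$ let $A^{(1)}$ be the set of limits of convergent sequences in $A$, and put $A^{(2)}=(A^{(1)})^{(1)}$. The space $X$ is \emph{sequential of order at most $2$} if $\overline{A}=A^{(2)}$ for all $A\subseteq X$. Its \emph{tightness} is at most $\nu$ if each point of $\overline{A}$ is in the closure of a subset of $A$ of size at most $\nu$. Compact sequential spaces are sequentially compact and have countable tightness.

A \emph{local $\pi$-base} at $y$ in $F$ is a family of nonempty open subsets of $F$ such that each neighborhood of $y$ contains one of them. Its least size is denoted by $\pi\chi(y,F)$. We will use two classical results.

\begin{theorem}[\v{S}apirovski\u{\i} \cite{Sap}, see also {\cite[3.18]{Juhasz}}]
\label{thm:sap}
Let $K$ be compact and $\nu$ be an uncountable cardinal. If $K$ has a nonempty closed subset $F$ with $\pi\chi(y,F)\geq\nu$ for all $y\in F$, then $K$ maps continuously onto $[0,1]^\nu$.
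\end{theorem}

\begin{theorem}[Gleason \cite{Gleason}]
\label{thm:gleason}
Let $E$ be the Stone space of a complete Boolean algebra and $h:K\to K'$ be a continuous surjection of compact spaces. For each continuous $\rho:E\to K'$ there is a continuous $g:E\to K$ with $h\circ g=\rho$.
\end{theorem}

\subsection{Cardinal arithmetic}

The consistency of (H) was proved by Magidor \cite{Magidor}. By Gitik \cite{Gitik}, a measurable cardinal $\nu$ of Mitchell order $\nu^{++}$ suffices. From now on the ground model $V$ satisfies (H), and
\[
\mu=(2^{\aleph_0})^V,\qquad \gamma=\aleph_\omega,\qquad \kappa=\aleph_{\omega+1},\qquad \lambda=\aleph_{\omega+2}.
\]
Thus $\mu<\gamma$, and $\gamma^{\aleph_0}=\lambda^\gamma=\lambda$ holds in $V$.

\begin{theorem}[Shelah \cite{Shelah}, see also {\cite[Chapter 24]{Jech}}]
\label{thm:pcf}
Under (H) there are regular cardinals $\mu<\theta_0<\theta_1<\dots<\gamma$ such that every subset of $\prod_{n}\theta_n$ of size at most $\kappa$ has an upper bound in $\prod_n\theta_n$ modulo finite sets.
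\end{theorem}

Indeed, $\max\operatorname{pcf}\{\aleph_n:n\geq1\}=2^{\aleph_\omega}=\lambda$, so one can enumerate the cardinals $\aleph_n>\mu$ lying outside the pcf generator of $\kappa$. We fix such a sequence $(\theta_n)$.

We also need the free set theorem of Hajnal \cite{Hajnal}: if $\nu^+<\lambda$ and $\Gamma(x)\subseteq\lambda$ has size at most $\nu$ for each $x<\lambda$, then there is $H\subseteq\lambda$ of size $\lambda$ such that $x\notin\Gamma(y)$ for all distinct $x,y\in H$.

\section{An iteration of small posets}
\label{sec:forcing}

In this section we define the model and analyze how its subsets of $\omega$ are placed over small submodels.

\begin{definition}
For $t\leq\lambda$ let $\bP_t$ consist of the finite functions $q$ with $\dom(q)\subseteq t$ and values $q(\tau)=(s^q_\tau,e^q_\tau)\in 2^{<\omega}\times[\gamma]^{<\omega}$. We call $s^q_\tau$ the \emph{stem} at $\tau$. By recursion on $t$ we order $\bP_t$ and, for $t<\lambda$, choose $\bP_t$-names $\dot F_{t,i}$, $i<\gamma$, for subsets of $\omega$. We let $r\leq q$ if $\dom(q)\subseteq\dom(r)$ and for all $\tau\in\dom(q)$:
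\begin{itemize}
\item $s^q_\tau\subseteq s^r_\tau$ and $e^q_\tau\subseteq e^r_\tau$;
\item $r\rest\tau\Vdash b\in\dot F_{\tau,i}$ whenever $i\in e^q_\tau$, $b\geq|s^q_\tau|$ and $s^r_\tau(b)=1$.
\end{itemize}
For $t<\kappa$ we take $\dot F_{t,i}=\check\omega$. The remaining names are chosen so that every $\gamma$-sequence of nice $\bP_\lambda$-names for subsets of $\omega$ occurs as some $(\dot F_{t,i})_{i<\gamma}$. Put $\bP=\bP_\lambda$.
\end{definition}

This is a finite support iteration of Mathias--Prikry forcings. Conditions with the same stems on their common domain are compatible, so $\bP$ is ccc. The required bookkeeping is possible because $\lambda$ is regular and $\lambda^\gamma=\lambda$. Fix a $\bP$-generic filter $G$ and put $Y_t=\{b:\exists_{q\in G}\ s^q_t(b)=1\}$.

\begin{proposition}
\label{prop:basic}
The following hold in $V[G]$.
\begin{itemize}
\item[(a)] $\cc\leq\lambda$, and every centered family of size at most $\gamma$ has a pseudointersection.
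\item[(b)] Every subset of $\prod_n\theta_n$ of size at most $\kappa$ is bounded modulo finite sets.
\item[(c)] There is a family $\cA\subseteq[\gamma]^{\aleph_0}$ of size $\lambda$ such that each countable set has infinite intersection with at most $\mu$ members of $\cA$.
\end{itemize}
\end{proposition}

\begin{proof}
(a): There are $\lambda$ nice names for subsets of $\omega$. A nonempty centered family of size at most $\gamma$ equals $\{F_{t,i}:i<\gamma\}$ for some $t$, and then $Y_t$ is its pseudointersection.

\medskip

(b): Take a $\kappa$-sequence of names for elements of $\prod_n\theta_n$. By ccc, each of them is forced to lie pointwise below an element of $\prod_n\theta_n$ from $V$. Apply Theorem \ref{thm:pcf} in $V$.

\medskip

(c): In $V$, the branches of the tree $\gamma^{<\omega}$ give an almost disjoint family $\cA\subseteq[\gamma]^{\aleph_0}$ of size $\lambda$. Each countable subset of $\gamma$ in $V[G]$ is covered by a countable $S\in V$. The infinite traces of members of $\cA$ on $S$ are distinct subsets of $S$ lying in $V$, so there are at most $\mu$ of them.
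\end{proof}

Let $\bB\in V$ be the Boolean completion of $\bP$. We identify conditions with their images in $\bB$. For all $t<\lambda$, $i<\gamma$ and $b\in\omega$ fix a maximal antichain $Z_{t,i,b}$ of $\bP_t$ whose members decide $b\in\dot F_{t,i}$. The sets $\Sigma$, $L$, $T$ and $S$ below always belong to $V$.

\begin{definition}
For $q\in\bP$ put $\supp(q)=\bigcup_{t\in\dom(q)}\{t\}\times(e^q_t\cup\{0\})$.
\begin{itemize}
\item A set $\Sigma\subseteq\lambda\times\gamma$ is \emph{closed} if $\supp(q)\subseteq\Sigma$ whenever $(t,i)\in\Sigma$ and $q\in\bigcup_b Z_{t,i,b}$. The least closed superset of $a\subseteq\lambda\times\gamma$ is denoted by $\overline{a}$. A set $L\subseteq\lambda$ is \emph{closed} if $L\times\gamma$ is closed.
\item $\bO(\Sigma)$ is the set of all joins in $\bB$ of finite meets of conditions $q$ with $\supp(q)\subseteq\Sigma$. A name $\dot W$ for a subset of $\omega$ is a \emph{$\Sigma$-name} if all values $\bv{b\in\dot W}$ and $\bv{b\notin\dot W}$ are in $\bO(\Sigma)$.
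\end{itemize}
\end{definition}

Unions of closed sets are closed. By ccc, $\overline{a}$ is countable for countable $a$. Hence every name for a subset of $\omega$ is a $\Sigma$-name for some countable closed $\Sigma$, and every such $\Sigma$ is contained in $T\times\gamma$ for some closed $T$ of size at most $\gamma$.

\begin{proposition}
\label{prop:restriction}
Let $L\subseteq\lambda$ be closed and $q,r\in\bP$.
\begin{itemize}
\item[(a)] If $\dom(r)\subseteq L$ and $r\leq q\rest L$, then $r\cup q\rest(\lambda\setminus L)$ extends $r$ and $q$.
\item[(b)] If $r\leq q$, then $r\rest L\leq q\rest L$.
\item[(c)] If $x\in\bO(L\times\gamma)$ and $q\wedge x=0$, then $(q\rest L)\wedge x=0$.
\end{itemize}
In particular, $\bP\rest L=\{q\in\bP:\dom(q)\subseteq L\}$ is a complete suborder of $\bP$.
\end{proposition}

\begin{proof}
(a): This is immediate, as no stem of $q$ outside $L$ gets longer.

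\medskip

(b): We prove this for conditions in $\bP_t$ by induction on $t$. Limit steps are trivial. For the step from $t$ to $t+1$ it suffices to check that if $t\in L$ and $r\in\bP_t$ forces $b\in\dot F_{t,i}$, then so does $r\rest L$. Otherwise some $r'\in\bP_t$ extends both $r\rest L$ and a member of $Z_{t,i,b}$ forcing $b\notin\dot F_{t,i}$. The latter has domain contained in $L$. By the inductive hypothesis $r'\rest L$ extends both as well, and by (a) it is compatible with $r$, a contradiction.

\medskip

(c): Otherwise some $r$ extends $q\rest L$ and finitely many members of $\bP\rest L$ whose meet is below $x$. By (b) the same is true of $r\rest L$, which by (a) is compatible with $q$.
\end{proof}

For closed $L$ write $G_L=G\cap(\bP\rest L)$. Each subset of $\omega$ in $V[G_L]$ has a $\Sigma$-name for some countable closed $\Sigma\subseteq L\times\gamma$.

Let $\langle t,s,e\rangle$ be the condition with domain $\{t\}$ and value $(s,e)$. Every condition is the meet of its restrictions to single coordinates. For $S\subseteq\lambda$ let $\bB(S)$ be the complete subalgebra of $\bB$ generated by all $\langle t,s,\emptyset\rangle$ with $t\in S$. If $S$ is countable, then $|\bB(S)|\leq\mu$ by ccc. We write $\dom(\Sigma)$ for the projection of $\Sigma$ to $\lambda$.

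\begin{proposition}
\label{prop:interpolation}
Let $\Sigma$ and $\Sigma'$ be closed, $x\in\bO(\Sigma)$, $x'\in\bO(\Sigma')$ and $x\wedge x'=0$. Then there is $d\in\bB(\dom(\Sigma)\cap\dom(\Sigma'))$ such that $x\leq d$ and $d\wedge x'=0$.
\end{proposition}

\begin{proof}
We prove this for $\Sigma,\Sigma'\subseteq t\times\gamma$ by induction on $t\leq\lambda$. If $x=\bigvee_j x_j$, $x'=\bigvee_k x'_k$ and $d_{jk}$ works for $x_j$ and $x'_k$, then $\bigvee_j\bigwedge_k d_{jk}$ works for $x$ and $x'$. So we may assume that $x$ and $x'$ are finite meets of one-coordinate conditions with supports in $\Sigma$ and $\Sigma'$, respectively. Let $\tau$ be the largest coordinate that occurs, and let $m$ bound the lengths of the stems at $\tau$.

Fix $s\in2^m$ and a factor $\langle\tau,s_0,e_0\rangle$. Its meet with $\langle\tau,s,\emptyset\rangle$ is $0$ if $s_0\not\subseteq s$, and otherwise it is
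\[
\langle\tau,s,e_0\rangle\wedge\bigwedge\left\{\bv{b\in\dot F_{\tau,i}}: i\in e_0,\ b\geq|s_0|,\ s(b)=1\right\}.
\]
Also, $\langle\tau,s,e_0\rangle\wedge\langle\tau,s,e_1\rangle=\langle\tau,s,e_0\cup e_1\rangle$. As $\Sigma$ and $\Sigma'$ are closed, we can write
\[
x\wedge\langle\tau,s,\emptyset\rangle=x_s\wedge\langle\tau,s,e\rangle,\qquad
x'\wedge\langle\tau,s,\emptyset\rangle=x'_s\wedge\langle\tau,s,e'\rangle,
\]
where $x_s\in\bO(\Sigma\cap(\tau\times\gamma))$ and $x'_s\in\bO(\Sigma'\cap(\tau\times\gamma))$. Here $x_s=x$ if $\tau$ does not occur in $x$, and likewise for $x'$.

The condition $\langle\tau,s,e\cup e'\rangle$ is compatible with every member of $\bP_\tau$, so $x_s\wedge x'_s=0$. Let $d_s$ be given by the inductive hypothesis for $x_s$ and $x'_s$. Recall that the conditions $\langle\tau,s,\emptyset\rangle$, $s\in2^m$, form a maximal antichain. If $\tau$ occurs in both $x$ and $x'$, then $\tau\in\dom(\Sigma)\cap\dom(\Sigma')$ and we put $d=\bigvee_s(d_s\wedge\langle\tau,s,\emptyset\rangle)$. If $\tau$ does not occur in $x'$, put $d=\bigvee_s d_s$. If it does not occur in $x$, put $d=\bigwedge_s d_s$.
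\end{proof}

\begin{definition}
Let $R\subseteq\cP(\omega)$ and $W_1,\dots,W_k\subseteq\omega$. A set $\cC\subseteq R^k$ is a \emph{separator over $R$} for $W_1,\dots,W_k$ if:
\begin{itemize}
\item $D_1\cap\dots\cap D_k$ is finite for each $(D_1,\dots,D_k)\in\cC$;
\item whenever $B_j\in R$ and $B_j\subseteq^*W_j$ for all $j$, there is $(D_1,\dots,D_k)\in\cC$ with $B_j\subseteq^* D_j$ for all $j$.
\end{itemize}
\end{definition}

\begin{proposition}
\label{prop:centered}
Let $L$ be closed and $\gamma\subseteq L$. In $V[G]$, any $W_1,\dots,W_k\subseteq\omega$ with finite intersection have a countable separator over $\cP(\omega)\cap V[G_L]$.
\end{proposition}

\begin{proof}
Choose names $\dot W_j$ and $m\in\omega$ such that $\bigcap_j\dot W_j\subseteq m$ is forced by all conditions. Let $T$ be a closed set of size at most $\gamma$ such that all $\dot W_j$ are $(T\times\gamma)$-names.

Work in $V[G_L]$. The reals $Y_t$, $t<\gamma$, are distinct, so $\cc\geq\gamma$. By the Hewitt--Marczewski--Pondiczery theorem, the power $(2^{<\omega})^T$ of the discrete space $2^{<\omega}$ has a countable dense subset $H$. For $h\in H$ put
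\begin{align*}
Q_h&=\{q\in\bP\rest(L\cup T): q\rest L\in G_L\text{ and }s^q_t=h(t)\text{ for all }t\in\dom(q)\setminus L\},\\
D^h_j&=\{b\in\omega:\exists_{q\in Q_h}\ q\Vdash b\in\dot W_j\}.
\end{align*}
Any finitely many members of $Q_h$ have a common extension: take a common extension in $G_L$ of their restrictions to $L$, and outside $L$ take the unions of the sets $e^q_t$. Therefore $\bigcap_j D^h_j\subseteq m$.

Now suppose that $B_j\in V[G_L]$ and $B_j\subseteq^* W_j$ for all $j$. Take $(\bP\rest L)$-names $\dot B_j$, $m'\in\omega$ and $q\in G$ forcing $\dot B_j\setminus m'\subseteq\dot W_j$ for all $j$. By Proposition \ref{prop:restriction}(c) we may assume that $\dom(q)\subseteq L\cup T$. Then $q\in Q_h$ for some $h\in H$. Given $b\in B_j\setminus m'$, choose $r\in G_L$ extending $q\rest L$ and forcing $b\in\dot B_j$. The condition $r\cup q\rest(T\setminus L)$ is in $Q_h$ and forces $b\in\dot W_j$. Hence $B_j\subseteq^*D^h_j$ for all $j$.
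\end{proof}

Fix a large regular cardinal $\chi$. A \emph{small model} is an elementary submodel $N\in V$ of $H(\chi)^V$ such that $|N|=\gamma$, $\gamma\subseteq N$, and $N$ contains the iteration and the antichains $Z_{t,i,b}$ as indexed families. For such $N$ put
\[
R_N=\cP(\omega)\cap N[G].
\]
This is a Boolean algebra of size $\gamma$ containing $\Fin$. The set $L=N\cap\lambda$ is closed, $\gamma\subseteq L$ and $R_N\subseteq V[G_L]$.

\begin{proposition}
\label{prop:models}
The following hold in $V[G]$.
\begin{itemize}
\item[(a)] For each $W\subseteq\omega$ there is a family $\cS(W)$ of size at most $\gamma$ with the following property. If $N$ is a small model, $B\in R_N$ and $B\subseteq^*W$, then $B\subseteq^*D\subseteq^*W$ for some $D\in\cS(W)\cap R_N$.
\item[(b)] If $N$ is a small model, then any $W_1,\dots,W_k\subseteq\omega$ with finite intersection have a separator over $R_N$ of size at most $\mu$.
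\end{itemize}
\end{proposition}

\begin{proof}
For countable $S\subseteq\lambda$ let $\cE(S)$ consist of the sets $\{b:d_b\in G\}$, where $(d_b)_{b\in\omega}\in V$ is a sequence in $\bB(S)$ and $G$ is regarded as an ultrafilter on $\bB$. Then $|\cE(S)|\leq\mu$.

Let $N$ be a small model and $L=N\cap\lambda$. Since $\mu\subseteq N$, all subsets in $V$ of a countable member of $N$ belong to $N$, and $\cE(S)\subseteq R_N$ for countable $S\in N$. We first prove the following statement.

\smallskip

$(*)$ \emph{Suppose that $W$ has a $\Sigma$-name $\dot W$, where $\Sigma\subseteq T\times\gamma$ is countable and both $\Sigma$ and $T$ are closed. If $B\in R_N$ and $B\subseteq^*W$, then there are a finite $a\subseteq(T\setminus L)\times\gamma$ and $D\in R_N\cap\cE(\dom(\Sigma\cup\overline{a}))$ with $B\subseteq^*D\subseteq^*W$.}

\smallskip

Take a name $\dot B\in N$ for $B$, $m\in\omega$ and $q\in G$ forcing $\dot B\setminus m\subseteq\dot W$. By Proposition \ref{prop:restriction}(c) we may assume that $\dom(q)\subseteq L\cup T$. Put $q'=q\rest L$, $q''=q\rest(T\setminus L)$ and $a=\supp(q'')$. As $q'\in N$, there is a countable closed $\Sigma'\in N$ such that $\supp(q')\subseteq\Sigma'$ and $\dot B$ is a $\Sigma'$-name. For $b\geq m$ the elements
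\[
q'\wedge\bv{b\in\dot B}\in\bO(\Sigma')\quad\text{and}\quad q''\wedge\bv{b\notin\dot W}\in\bO(\Sigma\cup\overline{a})
\]
are disjoint. Apply Proposition \ref{prop:interpolation} in $V$ to obtain $d_b\in\bB(S)$ above the first and disjoint from the second, where $S=\dom(\Sigma')\cap\dom(\Sigma\cup\overline{a})$. Then $S\in N$, and $D=\{b\geq m:d_b\in G\}\in\cE(S)$ is as required in $(*)$.

\medskip

(a): Fix $\Sigma$ and $T$ for $W$ as in $(*)$, with $|T|\leq\gamma$. Let $\cS(W)$ be the union of the families $\cE(\dom(\Sigma\cup\overline{a}))$ over all finite $a\subseteq T\times\gamma$.

\medskip

(b): Let $\cC$ be the countable separator given by Proposition \ref{prop:centered}. Each entry $D$ of a tuple from $\cC$ lies in $V[G_L]$, so $(*)$ applies to it with $T=L$ and hence with $a=\emptyset$. Thus there is a family $\cE_D\subseteq R_N$ of at most $\mu$ sets almost contained in $D$, such that every member of $R_N$ almost contained in $D$ is almost contained in one of them. The union of the products $\cE_{D_1}\times\dots\times\cE_{D_k}$ over $(D_1,\dots,D_k)\in\cC$ is the desired separator.
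\end{proof}

\section{From long sequences to ordinary ones}
\label{sec:diagonal}

In this section we work in $V[G]$ and prove the combinatorial result on which both applications rest. Ultrafilters are assumed to contain all cofinite sets.

\begin{definition}
Let $N$ be a small model and $u$ be an ultrafilter of the algebra $R_N$. A set $W\subseteq\omega$ is \emph{$u$-thin} if there is a family of at most $\mu$ sets from $R_N\setminus u$ such that each $B\in R_N$ with $B\subseteq^*W$ is almost contained in one of them. By $u^\#$ we denote the family of all subsets of $\omega$ which are not $u$-thin.
\end{definition}

\begin{proposition}
\label{prop:thin}
Let $N\subseteq N'$ be small models, and let $u$ and $u'$ be ultrafilters of $R_N$ and $R_{N'}$, respectively.
\begin{itemize}
\item[(a)] The family $u^\#$ contains $u$ and is centered.
\item[(b)] If $u^\#\cap R_{N'}\subseteq u'$, then $u^\#\subseteq(u')^\#$.
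\end{itemize}
\end{proposition}

\begin{proof}
(a): If $W\in u$, then $W$ itself is not almost contained in any member of $R_N\setminus u$, so $W\in u^\#$. Suppose that $W_1,\dots,W_k\in u^\#$ have finite intersection, and let $\cC$ be a separator given by Proposition \ref{prop:models}(b). As $W_j$ is not $u$-thin, there is $B_j\in R_N$ with $B_j\subseteq^*W_j$ such that every entry of a tuple from $\cC$ which almost contains $B_j$ belongs to $u$. Take $(D_1,\dots,D_k)\in\cC$ with $B_j\subseteq^*D_j$ for all $j$. These are members of $u$ with finite intersection, a contradiction.

\medskip

(b): Suppose that $W$ is $u'$-thin, as witnessed by a family of at most $\mu$ sets from $R_{N'}\setminus u'$. By the assumption, each of these sets is $u$-thin. The union of the families witnessing this shows that $W$ is $u$-thin.
\end{proof}

\begin{theorem}
\label{thm:diagonal}
Let $\cH$ be a filter on $\omega$ containing all cofinite sets. Call $\cF\subseteq\cP(\omega)$ \emph{admissible} if $|\cF|\leq\gamma$ and $\cF\cup\cH$ is centered. Suppose that to each admissible $\cF$ there is assigned a family $\cB(\cF)$ of at most $\gamma$ pseudointersections of $\cF$, such that each member of $\cH$ almost contains a member of $\cB(\cF)$.

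Then there are admissible families $\cF_\alpha$, $\alpha<\kappa$, and ordinals $\alpha_n<\kappa$, $n\in\omega$, with the following property. If $U\subseteq\omega$ almost contains a member of $\cB(\cF_\alpha)$ for $\kappa$ many $\alpha$, then for all but finitely many $n$ the set $U$ has infinite intersection with every member of $\cB(\cF_{\alpha_n})$.
\end{theorem}

\begin{proof}
Fix a well-ordering of the ultrafilters on $\omega$. In $V$, choose an increasing continuous chain $(N_\alpha)_{\alpha<\kappa}$ of small models with $(N_\beta)_{\beta\leq\alpha}\in N_{\alpha+1}$, such that $N_0$ contains names for this well-ordering, for $\cH$ and for the map $\cB$. Put $R_\alpha=R_{N_\alpha}$. Then $R_\zeta=\bigcup_{\alpha<\zeta}R_\alpha$ for limit $\zeta$.

\medskip

\textbf{The construction}

\medskip

We define an increasing sequence of centered families $\cH_\alpha$ and ultrafilters $u_\alpha$ of $R_\alpha$. Start with $\cH_0=\cH$ and take unions at limit stages. Given $\cH_\alpha$, let $u_\alpha$ be the trace on $R_\alpha$ of the first ultrafilter on $\omega$ containing $\cH_\alpha$, and put
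\[
\cH_{\alpha+1}=\begin{cases}
u_\alpha^\#, & \text{if }\cf(\alpha)>\mu,\\
\cH_\alpha\cup u_\alpha, & \text{otherwise.}
\end{cases}
\]
In both cases $\cH_{\alpha+1}$ is centered and contains $u_\alpha$ (Proposition \ref{prop:thin}(a)).

The family $u_\alpha$ is admissible, so we may put $\cB_\alpha=\cB(u_\alpha)$. The recursion up to $\alpha$ is definable from parameters in $N_{\alpha+1}[G]\prec H(\chi)^{V[G]}$. Hence $\cB_\alpha\in N_{\alpha+1}[G]$. As $|\cB_\alpha|\leq\gamma$, we get $\cB_\alpha\subseteq R_{\alpha+1}$.

It remains to check that $\cH_\zeta\subseteq u_\zeta^\#$ when $\cf(\zeta)>\mu$, assuming that the sequence $(\cH_\alpha)_{\alpha\leq\zeta}$ is increasing. For such $\zeta$ we have:
\begin{equation}
\label{eq:cofinal}
\begin{split}
&\text{if $W$ almost contains a member of $\cB_\alpha$ for cofinally many $\alpha<\zeta$,}\\
&\text{then $W\in u_\zeta^\#$.}
\end{split}
\end{equation}
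Indeed, any $\mu$ sets from $R_\zeta\setminus u_\zeta$ lie in $R_\alpha\setminus u_\alpha$ for all sufficiently large $\alpha<\zeta$. The members of $\cB_\alpha$ are then infinite sets from $R_\zeta$ which are almost disjoint from all of them, so these $\mu$ sets cannot witness that $W$ is $u_\zeta$-thin.

By \eqref{eq:cofinal} and the assumption on $\cB$ we have $\cH\subseteq u_\zeta^\#$. For $\alpha<\zeta$ we have $u_\alpha\subseteq u_\zeta\subseteq u_\zeta^\#$. If moreover $\cf(\alpha)>\mu$, then $u_\alpha^\#\cap R_\zeta\subseteq\cH_\zeta\cap R_\zeta\subseteq u_\zeta$, so $u_\alpha^\#\subseteq u_\zeta^\#$ by Proposition \ref{prop:thin}(b). Since $\cH_\zeta$ is the union of these families, $\cH_\zeta\subseteq u_\zeta^\#$. This completes the construction. We put $\cF_\alpha=u_\alpha$.

\medskip

\textbf{The choice of the ordinals $\alpha_n$}

\medskip

Let $u=\bigcup_{\alpha<\kappa}u_\alpha$ and note that $|u|\leq\kappa$. Fix $P\in u$ and $n\in\omega$. The centered family $\bigcup_{\alpha<\kappa}\cH_\alpha$ contains $\{P\}\cup u_{\theta_n}^\#$, so $\omega\setminus P\notin u_{\theta_n}^\#$. By \eqref{eq:cofinal} there is $f_P(n)<\theta_n$ such that $P$ has infinite intersection with every member of $\cB_\alpha$ whenever $f_P(n)\leq\alpha<\theta_n$. Using Proposition \ref{prop:basic}(b), choose $(\alpha_n)\in\prod_n\theta_n$ which eventually dominates $f_P$ for all $P\in u$.

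Now suppose that $U$ almost contains a member of $\cB_\alpha$ for $\kappa$ many $\alpha$, and let $\cS(U)$ be as in Proposition \ref{prop:models}(a). Since $|\cS(U)|<\kappa$, there is $\xi<\kappa$ with $\cS(U)\cap\bigcup_{\alpha<\kappa}R_\alpha\subseteq R_\xi$. Pick $\alpha\geq\xi$ and $B\in\cB_\alpha$ with $B\subseteq^*U$. There is
\[
D\in\cS(U)\cap R_{\alpha+1}\subseteq R_\alpha
\]
such that $B\subseteq^*D\subseteq^*U$. As $B$ is a pseudointersection of the ultrafilter $u_\alpha$, we get $D\in u_\alpha\subseteq u$. So for all but finitely many $n$ the set $D$, and hence also $U$, has infinite intersection with every member of $\cB_{\alpha_n}$.
\end{proof}

\section{Main results}
\label{sec:main}

When a sequence $(x_b)_{b\in\omega}$ in a space is fixed, we write $\tr(O)=\{b\in\omega:x_b\in O\}$.

\begin{theorem}
\label{thm:efimov}
In $V[G]$, every infinite compact space contains a nontrivial convergent sequence or a copy of $\beta\omega$.
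\end{theorem}

\begin{proof}
Let $K$ be an infinite compact space without nontrivial convergent sequences. We will show that:
\begin{itemize}
\item[(i)] $K$ maps continuously onto $[0,1]^\kappa$,
\item[(ii)] $K$ contains a copy of $\beta\omega$.
\end{itemize}

(i): Suppose otherwise, and fix an injective sequence $(x_b)_{b\in\omega}$ in $K$. For infinite $B\subseteq\omega$ let $F(B)$ be the nonempty closed set of cluster points of $(x_b)_{b\in B}$. By compactness, $B\subseteq^*\tr(O)$ for every open $O\supseteq F(B)$.

We claim that for each infinite $B$ there are $y\in F(B)$ and a family $\cC$ of at most $\gamma$ infinite subsets of $B$ such that
\begin{equation}
\label{eq:pi}
\text{$\tr(O)$ almost contains a member of $\cC$, for each open $O\ni y$.}
\end{equation}
Indeed, by Theorem \ref{thm:sap} some $y\in F(B)$ has a local $\pi$-base $\{O_i:i<\gamma\}$ in $F(B)$. Choose open sets $O'_i\subseteq K$ which meet $F(B)$ and satisfy $\overline{O'_i}\cap F(B)\subseteq O_i$. The sets $C_i=B\cap\tr(O'_i)$ are infinite and $F(C_i)\subseteq O_i$. Hence $\cC=\{C_i:i<\gamma\}$ satisfies \eqref{eq:pi}.

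Let $\cH$ be the filter of cofinite sets and $\cF$ be admissible. By Proposition \ref{prop:basic}(a), $\cF$ has a pseudointersection $B$. The sequence $(x_b)_{b\in B}$ does not converge, so $F(B)$ has at least two points. Their neighborhoods with disjoint closures give infinite sets $B^0,B^1\subseteq B$ with $F(B^0)\cap F(B^1)=\emptyset$. Applying the claim to these sets, we obtain distinct points $y^0(\cF)$, $y^1(\cF)$ and corresponding families $\cC^0$, $\cC^1$. Put $\cB(\cF)=\cC^0\cup\cC^1$.

Let $\cF_\alpha$ and $\alpha_n$ be given by Theorem \ref{thm:diagonal}, and write $y^j_\alpha=y^j(\cF_\alpha)$. By compactness there is
\[
z\in\bigcap_{\xi<\kappa}\overline{\{y^0_\alpha:\xi\leq\alpha<\kappa\}}.
\]
Let $O$ be an open neighborhood of $z$. It contains $y^0_\alpha$ for $\kappa$ many $\alpha$, and for each such $\alpha$ the set $\tr(O)$ almost contains a member of $\cB(\cF_\alpha)$, by \eqref{eq:pi}. Therefore, for all but finitely many $n$, the set $\tr(O)$ has infinite intersection with every member of $\cB(\cF_{\alpha_n})$. For such $n$ and $j<2$, \eqref{eq:pi} shows that each neighborhood of $y^j_{\alpha_n}$ meets $O$, that is, $y^j_{\alpha_n}\in\overline{O}$.

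As $K$ is regular, both $(y^0_{\alpha_n})_{n\in\omega}$ and $(y^1_{\alpha_n})_{n\in\omega}$ converge to $z$. Since $y^0_{\alpha_n}\neq y^1_{\alpha_n}$ for all $n$, one of them has infinitely many terms different from $z$, and thus has an injective subsequence. This is a contradiction.

\medskip

(ii): By (i) there is a continuous surjection $h:K\to[0,1]^\gamma$. Let $E$ be the Stone space of the algebra of regular open subsets of $2^\gamma$, and let $\rho:E\to2^\gamma\subseteq[0,1]^\gamma$ be the natural map. By Theorem \ref{thm:gleason} there is a continuous $g:E\to K$ with $h\circ g=\rho$.

Switching the value at a coordinate $\xi<\gamma$ is a homeomorphism of $2^\gamma$, and it induces a homeomorphism $\sigma_\xi$ of $E$. These homeomorphisms commute, and $\rho(\sigma_\xi(w))$ differs from $\rho(w)$ exactly at $\xi$. As $2^\gamma$ is ccc, each of its regular open subsets is the interior of the closure of a countable union of basic clopen sets. So each clopen subset of $E$ is invariant under all but countably many $\sigma_\xi$. Continuous real functions on $E$ are uniform limits of sequences of locally constant ones, hence the same is true for them.

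Fix $w\in E$. The points $g(\sigma_\xi(w))$, $\xi<\gamma$, are distinct, because their images under $h$ are. Let $\cA$ be as in Proposition \ref{prop:basic}(c). For $A\in\cA$ the sequence $(g(\sigma_\xi(w)))_{\xi\in A}$ does not converge to $g(w)$. So there are an infinite $A^*\subseteq A$ and a continuous $f_A:K\to[0,1]$ such that
\[
f_A(g(w))=0\quad\text{and}\quad f_A(g(\sigma_\xi(w)))=1\text{ for all }\xi\in A^*.
\]
The set $S_A=\{\xi<\gamma:f_A\circ g\circ\sigma_\xi\neq f_A\circ g\}$ is countable, so it has infinite intersection with at most $\mu$ members of $\cA$. By the free set theorem there is $\cA_0\subseteq\cA$ of size $\lambda$ such that $A\cap S_{A'}$ is finite for all distinct $A,A'\in\cA_0$.

Given distinct $A_1,\dots,A_k\in\cA_0$, choose $\xi_j\in A_j^*\setminus\bigcup_{l\neq j}S_{A_l}$ for each $j$. For $\varepsilon_1,\dots,\varepsilon_k\in\{0,1\}$ put $w_\varepsilon=\sigma_{\xi_1}^{\varepsilon_1}\circ\dots\circ\sigma_{\xi_k}^{\varepsilon_k}(w)$. The function $f_{A_j}\circ g$ is invariant under $\sigma_{\xi_l}$ for $l\neq j$, so $f_{A_j}(g(w_\varepsilon))=\varepsilon_j$ for all $j$. By compactness, the range of
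\[
\varphi=(f_A)_{A\in\cA_0}:K\to[0,1]^{\cA_0}
\]
contains $\{0,1\}^{\cA_0}$.

Since $\cc\leq\lambda$, there is an embedding $\iota:\beta\omega\to\{0,1\}^{\cA_0}$. For each $n\in\omega$ choose a point of $\varphi^{-1}[\{\iota(n)\}]$, and extend this choice to a continuous $\psi:\beta\omega\to K$. Then $\varphi\circ\psi=\iota$, so $\psi$ is an embedding.
\end{proof}

\begin{corollary}
\label{cor:BW}
In $V[G]$ the following are equivalent for every ideal $\I$ on $\omega$:
\begin{itemize}
\item[(a)] $\I$ is nowhere maximal,
\item[(b)] every infinite compact $\BW(\I)$ space contains a nontrivial convergent sequence.
\end{itemize}
In particular, (b) holds for all Borel ideals.
\end{corollary}

\begin{proof}
(a)$\implies$(b): If $A\notin\I$ and $(n)_{n\in A}$ is $\I$-convergent in $\beta\omega$, then $A$ does not split into two sets outside $\I$. Hence $\beta\omega\notin\BW(\I)$. The class $\BW(\I)$ is closed under taking closed subspaces, so Theorem \ref{thm:efimov} applies.

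\medskip

(b)$\implies$(a): If the restriction of $\I$ to some $A\notin\I$ is maximal, then all compact spaces are in $\BW(\I)$, including $\beta\omega$.
\end{proof}

We now turn to iterated limits.

\begin{theorem}
\label{thm:double}
In $V[G]$, let $X$ be a regular sequentially compact space of tightness at most $\aleph_\omega$, and let $z$ be a cluster point of a sequence $(x_b)_{b\in\omega}$ in $X$. Then there are convergent subsequences $(x_b)_{b\in B_n}$, $n\in\omega$, whose limits converge to $z$. In particular, $(x_{k(n,m)})_{(n,m)\in\omega^2}$ is $\Fin^2$-convergent to $z$, where $k(n,m)$ is the $m$-th element of $B_n$.
\end{theorem}

\begin{proof}
Let $\cH$ be the filter generated by the cofinite sets and the sets $\tr(O)$, where $O$ is an open neighborhood of $z$. Fix an admissible $\cF$. Let $Y$ be the set of limits of those convergent subsequences $(x_b)_{b\in B}$ for which $B$ is a pseudointersection of $\cF$.

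For each open $O\ni z$ the family $\cF\cup\{\tr(O)\}$ has a pseudointersection, by Proposition \ref{prop:basic}(a). By sequential compactness, $Y$ meets $\overline{O}$. Since $X$ is regular, $z\in\overline{Y}$. Choose $Y_0\subseteq Y$ of size at most $\gamma$ with $z\in\overline{Y_0}$, and form $\cB(\cF)$ by picking one witnessing set $B$ for each point of $Y_0$. Each member of $\cH$ almost contains a member of $\cB(\cF)$.

Let $\cF_\alpha$ and $\alpha_n$ be given by Theorem \ref{thm:diagonal}. Pick $B_n\in\cB(\cF_{\alpha_n})$ and let $y_n$ be the limit of $(x_b)_{b\in B_n}$. If $O\ni z$ is open, then $\tr(O)$ almost contains a member of $\cB(\cF_\alpha)$ for every $\alpha<\kappa$. So for all but finitely many $n$ the set $\tr(O)\cap B_n$ is infinite, which gives $y_n\in\overline{O}$. By regularity, $(y_n)_{n\in\omega}$ converges to $z$.
\end{proof}

\begin{corollary}
\label{cor:order}
In $V[G]$, every regular sequentially compact space of countable tightness is sequential of order at most $2$. In particular, every compact sequential space has sequential order at most $2$.
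\end{corollary}

\begin{proof}
Each $z\in\overline{A}\setminus A$ is a cluster point of a sequence in $A$, so $z\in A^{(2)}$ by Theorem \ref{thm:double}.
\end{proof}

\begin{remark}
The number $2$ cannot be lowered. It is the sequential order of the one-point compactification of the Mr\'owka space of an infinite maximal almost disjoint family.
\end{remark}

\begin{corollary}
If it is consistent that there is a measurable cardinal $\nu$ of Mitchell order $\nu^{++}$, then each of the following is independent of ZFC:
\begin{itemize}
\item[(a)] there is an Efimov space,
\item[(b)] there is a compact sequential space of sequential order greater than $2$.
\end{itemize}
\end{corollary}

\begin{proof}
Both statements hold under CH \cite{Fed75,Bashkirov}. By \cite{Gitik}, (H) is consistent. Both fail in the extension $V[G]$ of a model of (H), by Theorem \ref{thm:efimov} and Corollary \ref{cor:order}.
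\end{proof}

\section{Concluding remarks}
\label{sec:last}

It is instructive to compare our model with Dow's theorem \cite{DowSplit}, according to which the nonexistence of Efimov spaces implies $\cf([\mathfrak{s}]^{\aleph_0})>\mathfrak{s}$ or $2^{\mathfrak{s}}=2^{\cc}$. Our model satisfies the first alternative. Indeed, $\mathfrak{s}\geq\kappa$ by Proposition \ref{prop:basic}(a). The Cohen reals $Y_t$, $t<\kappa$, form a splitting family, because each real lies in $V[G_T]$ for a closed $T$ of size at most $\gamma$. Finally, $\cf([\kappa]^{\aleph_0})>\kappa$ by Proposition \ref{prop:basic}(c).

The first alternative requires large cardinals, while the second does not. This leaves the following questions:
\begin{itemize}
\item Is the nonexistence of Efimov spaces consistent relative to ZFC alone? Is it consistent with $\cc<\aleph_\omega$?
\item What are the answers to the same two questions for compact sequential spaces of order greater than $2$?
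\end{itemize}

Theorem \ref{thm:efimov} provides convergent sequences in a space, but not convergent subsequences of a given sequence. In particular, we do not know whether the following statements hold in $V[G]$:
\begin{itemize}
\item Every compact space of countable tightness is sequentially compact. By Corollary \ref{cor:order}, all such spaces would then be sequential of order at most $2$.
\item For every $\mathbf{F_\sigma}$ ideal $\I$, all compact $\BW(\I)$ spaces are sequentially compact.
\end{itemize}

\end{document}
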